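# SELF-CALIBRATING BUMP HUNTING

Claude

*Autonomous unpublished manuscript*

Tests for the number of modes of a density have been of two kinds. Bootstrap-calibrated tests resolve bumps of width $n^{-1/5}$, but their level is justified only asymptotically, and only for densities of prescribed shape at the turning points. Tests that are valid for all densities fall short of that resolution. We construct a test with both properties. Its level is at most $\alpha$ for every sample size, every $k$ and every density with at most $k$ modes, and it has no bandwidth or pilot estimator. Calibration is achieved by conditioning on the monotone fits to the data. We show that the sample size needed to detect a bump is governed by the number of places in which the underlying density could conceal a bump of that size, and we prove a matching lower bound at every $k$-modal density. Up to constant factors in sample size and bump width, the test does as well as one designed with knowledge of the density and of the size of the bump. Against any alternative with a bounded number of modes, it needs at most two logarithmic factors more data than a test which knows the alternative exactly.

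*AMS 2000 subject classifications.* Primary 62G10; secondary 62G07, 62G20.

*Key words and phrases.* Calibration, concave majorant, conditional test, critical bandwidth, dip test, local minimax, mode test, multiscale inference.

**1. Introduction.** The basic task in bump hunting is to decide whether a density has more than $k$ modes. Silverman (1981) based a test on the least bandwidth for which a Gaussian kernel estimator has $k$ modes. Hall, Minnotte and Zhang (2004) asked whether estimators using only local information could do the same job. They showed that, for $k=1$, the critical bandwidth of a smooth, compactly supported kernel retains the size $n^{-1/5}$. They needed a single nondegenerate mode and steep tails, and they advised against such kernels when $k\ge2$.

Restrictions of this sort have little to do with the kernel. The size of the spurious bumps in a sample depends on how flat the true density is, and the null hypothesis leaves that open. A bootstrap calibration assumes a particular degree of flatness. A worst-case calibration allows for complete flatness everywhere, and loses power when the density has an ordinary peak. Can one test be valid for every $k$-modal density and yet, at each of them, be as sensitive as that density permits?

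We show that it can. In Section 2 we prove that, conditional on the least concave majorant of a sample from a decreasing density, local departures from concavity are dominated by variables of known distribution. This yields exact bounds for error probabilities, and the majorant itself indicates how many departures need be examined. In Section 3 we turn that result into a lower confidence bound for the number of modes, determine how many observations it requires, and prove optimality. Particular densities are treated in Section 4, and proofs are collected in Section 5.

For illustration, suppose a quadratic peak is split in two by a perturbation of width $h$ and height $h^2$. Our test detects the extra mode whenever $nh^5\to\infty$, and no test can do so if $nh^5\to0$. Methods based on a Kolmogorov confidence band need $h$ to be of order at least $n^{-1/6}$, and multiscale methods need the order $(n^{-1}\log n)^{1/5}$. Our conclusion holds for any $k$, and for normal or Cauchy tails. If instead the density has a flat stretch, the same test keeps its level and pays a logarithmic price, which we show to be unavoidable.

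The bandwidth test was studied by Mammen, Marron and Fisher (1992) and calibrated, for $k=1$, by Hall and York (2001). The dip and excess mass tests of Hartigan and Hartigan (1985) and Müller and Sawitzki (1991) were calibrated by Cheng and Hall (1998) and, for general $k$, by Ameijeiras-Alonso, Crujeiras and Rodríguez-Casal (2019). Cheng and Hall (1999) treated densities with a shoulder. All these calibrations are asymptotic. Finite-sample bounds for the number of modes go back to Donoho (1988); see also Davies and Kovac (2004) and Bauer et al. (2017). The closest results to ours on power are those of Dümbgen and Walther (2008) and Li et al. (2020). Their multiscale procedures are optimal in the worst case, with thresholds that do not respond to the flatness of the density.

Several of our tools have antecedents. The decomposition of a path along its concave majorant is due to Sparre Andersen (1954). Balabdaoui and Pitman (2011) used its Brownian form to obtain the law of the maximal gap under a flat density. Conditioning on the active constraints of a Gaussian model appears in Wollan and Dykstra (1986) and Cox and Shi (2023). Chetverikov (2019) and Zhao, Small and Su (2019) gain power by discarding constraints that are clearly satisfied. Cai, Low and Xia (2013) assess shape-constrained procedures separately at each function, as we do. To our knowledge the conditional inequality in Theorem 2.1, and the local optimality theory for counting modes, are new.

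## 2. Theory describing conditional calibration.

2.1. *Preliminaries.* Let $X_1,\ldots,X_n$ be a random sample from a density $f$ with distribution function $F$, and let $F_n$ be the empirical distribution function. We write $F(A)$ for the probability of an interval $A$, and $|A|$ for its length. Say that $f\in\mathcal F_k$ if there are real numbers $z_1\le\cdots\le z_{2k-1}$ such that, with $z_0=-\infty$ and $z_{2k}=\infty$,

(2.1) $f$ is nondecreasing on $(z_{j-1},z_j)$ for odd $j$, and nonincreasing there for even $j$.

Flat stretches, jumps, poles and arbitrary tails are all permitted.

Given points $x_0<\cdots<x_w$, let $G$ be the polygon through the points $(x_i,i)$, and let $\widehat G$ be its least concave majorant. The indices $i$ with $\widehat G(x_i)=i$ are the *contact indices*. They divide the points into *blocks*, and the *size* of a block is the number of spacings it contains. The *gap* is
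$$\Gamma=\max(\widehat G-G).$$
The gap is large when the points become denser towards the right somewhere. Indeed, for the empirical distribution function, the height of the chord over $[x-h,x+h]$ above the graph at $x$ is proportional to the slope of the triangular-kernel estimator with bandwidth $h$.

Let $0=U_0<U_1<\cdots<U_b=1$, where $U_1,\ldots,U_{b-1}$ are uniform order statistics, and put
$$K_b=\max_i\,(bU_i-i)-\min_i\,(bU_i-i).$$
Then $(K_b+1)/b$ is distributed as Kuiper's statistic for $b$ observations, whose exact law was given by Stephens (1965). If $x_0,\ldots,x_w$ have blocks of sizes $b_1,\ldots,b_J$ and gap $\Gamma$, define

$$p(x_0,\ldots,x_w)=1-\prod_{j=1}^J H_{b_j}(\Gamma),\qquad H_b(x)=P(K_b<x). \tag{2.2}$$

We take $p=1$ when $w=0$.

2.2. *Conditional validity.* Let $-\infty<z\le z'\le\infty$. The *run* on $(z,z')$ consists of $x_0=z$ together with the ordered observations $x_1<\cdots<x_w$ in that interval. Let $\mathcal G$ be the $\sigma$-field generated by the contact indices of the run and the corresponding points.

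THEOREM 2.1. *Assume $f$ is nonincreasing on $(z,z')$. Let $V$ be either the whole run, or a set of consecutive points lying in one of its blocks and having $\mathcal G$-measurable indices. Then, with $p(V)$ computed by applying* (2.2) *to the points of $V$,*
$$P\{p(V)\le t\mid\mathcal G\}\le t,\qquad 0<t<1.$$
*If $V$ is the whole run and $f$ is constant on $(z,z')$, equality holds on the event that some block has size at least* 2.

When $V$ is the whole run, (2.2) can be viewed as an exact form of Silverman's bootstrap. One resamples from the best monotone fit, but retains only those resamples that reproduce the fit. Long blocks make a given gap unremarkable, and short blocks make it significant.

## 3. A test for the number of modes.

3.1. *Methodology.* Fix $k$ and $\alpha\in(0,1)$, and consider a run. Suppose a block extends from index $v$ to index $v+b$. For each $j\ge0$ such that $\lambda=2^{-j}b\ge2$, form the index ranges
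$$[v+\tfrac12i\lambda,\;v+\tfrac12i\lambda+\lambda],\qquad 0\le i\le 2^{j+1}-2,$$
and round their ends outwards to integers. The resulting sets of points are *windows* of nominal length $\lambda$.

List the windows of all the blocks in decreasing order of nominal length, breaking ties by position, as $V_1,V_2,\ldots$. The run *fails* if

$$p(V_i)\le\frac{\alpha}{2k\,i(i+1)}\qquad\text{for some }i. \tag{3.1}$$

The threshold for a window therefore depends on the number of windows at least as long as itself. Stretches where the density falls steeply have only short blocks, and add nothing to that number.

Given candidates $z_1\le\cdots\le z_{2k-1}$, form the run on $(z_{j-1},z_j)$ for each even $j$. For odd $j$ do the same after reflecting the axis, so that the run starts from $z_j$. We *reject* $\mathcal F_k$ if, for every choice of candidates, at least one of the $2k$ runs fails.

Let $\widehat k$ be the least $k$ for which $\mathcal F_k$ is not rejected. Appending empty runs shows that $\mathcal F_k$ is rejected if and only if $\widehat k>k$. The count $\widehat k$ is affine invariant and is monotone in $\alpha$.

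THEOREM 3.1. *For all $n,k\ge1$ and all $f\in\mathcal F_k$, $P(\widehat k>k)\le\alpha$.*

Thus $\widehat k$ is a lower confidence bound for the number of modes. Donoho (1988) showed that no nontrivial upper bound exists.

3.2. *Sample size needed to detect a bump.* For an interval $A=[a,c]$, let $\ell_A$ be the chord of $F$ over $A$, and call
$$\kappa(A)=\max_A|F-\ell_A|$$
the *bend* of $A$. If $F(A)=s>0$, the *middle half* of $A$ is the set of $y\in A$ with $s/4\le F(y)-F(a)\le3s/4$.

Call $A$ a *rise of strength* $r>0$ if $\ell_A-F\ge r$ on its middle half, and a *fall of strength* $r$ if $F-\ell_A\ge r$ there. Necessarily $r\le s$. For example, if $f$ is nondecreasing on $A$ and $\kappa(A)>0$, then $A$ is a rise of strength $\kappa(A)/4$.

A *chain* of length $2k$ is a sequence $A_1,\ldots,A_{2k}$ of nonoverlapping intervals, ordered from left to right, which are falls for odd indices and rises for even ones. Such a chain exhibits $k$ troughs, and so $k+1$ modes.

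Let $N_f(s,\rho)$ be the greatest number of nonoverlapping bounded intervals, each having probability $s$ and bend at most $\rho$. These are the places where a bump of that size could be hidden. Define

$$\nu_f(s,r)=\sup_{\rho\ge r}\ \frac{s}{\rho^2}\,\log\{2+N_f(s,\rho)\}. \tag{3.2}$$

Since $N_f(s,\rho)\le1/s$,

$$\frac{s}{r^2}\log2\ \le\ \nu_f(s,r)\ \le\ \frac{s}{r^2}\log(2+s^{-1}). \tag{3.3}$$

THEOREM 3.2. *There is an absolute constant $C$ with the following property. Let $\alpha,\beta\in(0,1)$, and let $f$ be any density having a chain of length $2k$, with probabilities $s_j$ and strengths $r_j$. If*

$$n\ge C\max_j\Big\{\nu_f\Big(\frac{s_j}{20},r_j\Big)+\frac{s_j}{r_j^2}\log\frac{2k}{\alpha\beta}\Big\}, \tag{3.4}$$

*then $P(\widehat k>k)\ge1-\beta$.*

3.3. *Optimality.* Call $f$ an $(s,r)$-*ripple* of $f_0$ if it agrees with $f_0$ outside an interval of probability $5s$, and that interval is made up of five intervals of probability $s$ which are alternately rises and falls of strength $r$, beginning with a rise. Using five pieces ensures that a mode is added wherever the ripple is placed.

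Assume that:

(3.5) $f_0\in\mathcal F_k$, and $f_0$ has a chain of length $2k-2$.

The second requirement is empty when $k=1$. It holds for any smooth density with exactly $k$ modes.

THEOREM 3.3. *Let $\alpha+\beta<1$. There is a constant $C$, depending only on $k$, $\alpha$ and $\beta$, such that for each $f_0$ satisfying* (3.5), *all sufficiently small $s$ and all $0<r\le s/8$, the following is true. Suppose some test based on $n$ observations has level $\alpha$ on $\mathcal F_k$, and power at least $1-\beta$ at every $(s,r)$-ripple of $f_0$. Then:*

(i) *$n\ge C^{-1}\nu_{f_0}(20s,r)$;*

(ii) *the test of Section* 3.1, *based on $Cn$ or more observations, has power at least $1-\beta$ at every $(400s,r)$-ripple of $f_0$.*

The competing test may depend on $f_0$, $s$ and $r$, whereas ours uses none of them. Part (i) shows that (3.2) is the intrinsic cost of finding a bump, logarithmic factor included.

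Our last result concerns alternatives of arbitrary shape. Put
$$\mathcal H^2(f,\mathcal F_k)=\inf_{g\in\mathcal F_k}\int(f^{1/2}-g^{1/2})^2.$$
Any level-$\alpha$ test with power $1-\beta>\alpha$ at $f$, even one designed for $f$, requires $n\mathcal H^2(f,\mathcal F_k)\ge(1-\alpha-\beta)^2$. This follows from the usual bound for total variation in terms of Hellinger distance.

THEOREM 3.4. *There is an absolute constant $C$ such that, if $n\ge2$, $f\in\mathcal F_m$ with $m>k$, and*
$$n\,\mathcal H^2(f,\mathcal F_k)\ge Cm\,\log n\,\log\frac{2kn}{\alpha\beta},$$
*then $P(\widehat k>k)\ge1-\beta$.*

## 4. Properties for particular densities.

4.1. *Isolated stationary points.* Consider the condition

(4.1) $f_0$ is positive and continuously differentiable on an open interval and vanishes elsewhere, and on that interval $|f_0'|/f_0^2\ge c_0\operatorname{dist}(F_0,Z)^{\theta-1}$, where $F_0$ is the distribution function of $f_0$, $Z\subset[0,1]$ is finite, $\theta>1$ and $c_0>0$.

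With $\theta=2$ this covers the normal and Cauchy densities, normal mixtures with nondegenerate stationary points, and the densities treated by Hall, Minnotte and Zhang (2004). A cubic shoulder corresponds to $\theta=3$.

COROLLARY 4.1. *Assume* (4.1), *and let $h=h_n\to0$. Suppose $f_n$ agrees with $f_0$ outside an interval of probability $O(h)$, and has a chain of length $2k$. Suppose each member of the chain either has probability and strength bounded away from zero, or has probability of exact order $h$ and strength at least a constant multiple of $h^{\theta+1}$. If $nh^{2\theta+1}\to\infty$, then $P(\widehat k>k)\to1$ under $f_n$.*

To recover the example in Section 1, take $\theta=2$, let $f_0$ have exactly $k$ modes, and let $x_0$ be one of them, with $f_0''(x_0)<0$. Put
$$f_n(x)=f_0(x)+h^2\psi\{(x-x_0)/h\},$$
where $\psi$ is smooth and compactly supported, $\int\psi=0$, and $\psi(y)+\frac12f_0''(x_0)y^2$ has a trough. The new fall and rise have probability of order $h$ and strength of order $h^3$, so they are detected if $nh^5\to\infty$. The squared Hellinger distance from $f_n$ to $f_0$ is $O(h^5)$, so this rate cannot be improved.

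4.2. *Flat stretches.* If $f_0$ is constant on an interval of positive probability, then $N_{f_0}(s,\rho)$ is of order $1/s$ for every $\rho$. The upper bound in (3.3) is then of the correct order, and Theorem 3.3 shows that the factor $\log(1/s)$ is necessary. By (3.3) and Theorem 3.2, our test never pays more than this factor, which is also the one paid by multiscale methods.

The test is conservative in general, since it uses Bonferroni's inequality and must refute every choice of turning points. We have not optimised the constants, and we report no simulations.

## 5. Technical arguments.

In Sections 5.3 and 5.5, $C$ and $c$ denote positive absolute constants, whose values may change from line to line.

5.1. *Proofs of Theorems* 2.1 *and* 3.1. Let $b\ge2$, and put
$$\mathcal L=\{v: v_1<\cdots<v_{b-1}<1,\ v_i>i/b\text{ for all }i\},\qquad D(v)=\max_i\,(bv_i-i).$$

First we show that $D(v)$ is distributed as $K_b$ when $v$ is uniform on $\mathcal L$. The variables $b(U_i-U_{i-1})-1$, for $1\le i\le b$, are exchangeable and sum to zero. With probability 1, exactly one of their cyclic shifts has its first $b-1$ partial sums positive, namely the one that starts after the smallest partial sum. Since $K_b$ is invariant under cyclic shifts, its law is unchanged by conditioning on $(U_1,\ldots,U_{b-1})\in\mathcal L$. On that event $K_b=D$, which proves the claim.

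Next let $v$ have density on $\mathcal L$ proportional to $\prod_ig(v_i)$, where $g$ is nonincreasing. We use the FKG inequality [Karlin and Rinott (1980)]. It states that if a density $\phi$ satisfies $\phi(v\vee v')\phi(v\wedge v')\ge\phi(v)\phi(v')$, then bounded, coordinatewise nondecreasing functions have nonnegative covariance under $\phi$.

The uniform density on $\mathcal L$ satisfies this condition, because $\mathcal L$ is closed under coordinatewise maxima and minima. The indicator of $\{D\ge x\}$ is nondecreasing, while $\prod g(v_i)$ is bounded and nonincreasing on $\mathcal L$. Hence

$$P\{D(v)\ge x\}\le P(K_b\ge x)\qquad\text{for all }x. \tag{5.1}$$

Now consider the run. Given $w$, the points $x_1,\ldots,x_w$ have joint density proportional to $\prod f(x_i)$ on the ordered set. Condition on $\mathcal G$, on the contact indices of $V$, and on every point of the run that is not interior to a block of $V$.

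The only remaining restriction on the interior points of a block of $V$ is that the corresponding vertices of $G$ lie strictly below the chord of that block. Indeed, that chord lies on or below the majorant of the run. Moving the interior points subject to this restriction therefore changes neither majorant and neither set of contact indices.

It follows that different blocks of $V$ are conditionally independent. After an affine map onto $[0,1]$, the interior points of each have a density of the form leading to (5.1). The gap of $V$ is the maximum of the corresponding values of $D$, blocks of size 1 contributing zero. It is thus stochastically no larger than the maximum of independent variables $K_{b_j}$, and $p(V)$ is the tail probability of that maximum at the observed gap. This proves the inequality in Theorem 2.1. If $f$ is constant then (5.1) is an equality, and $K_b$ has a continuous law for $b\ge2$. This proves the rest of the theorem.

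For Theorem 3.1, take the candidates to be the points in (2.1). The list of windows of a run is $\mathcal G$-measurable and $\sum_i\{i(i+1)\}^{-1}=1$, so each run fails with probability at most $\alpha/(2k)$. Rejection requires that one of these $2k$ runs fail.

5.2. *A lemma on runs that do not fail.* Extend $G$ and $\widehat G$ to the right of $x_w$ by the constant value $w$. Then $\widehat G$ is still a concave majorant of $G$, and

(5.2) increments of $G$ and of $nF_n$ over subintervals of $[z,z']$ differ by at most 2.

The *gap over an interval* $B$ means the greatest distance between $G$ and the least concave majorant of its restriction to $B$. It does not decrease when $B$ is enlarged.

LEMMA 5.1. (i) *Let $A\subseteq[z,z']$ be a bounded interval, and suppose the chord of $G$ over $A$ exceeds $G$ at $y$ by $t>0$. Then $y$ is interior to a block, and the gap over the intersection of $A$ with that block is at least $t$.*

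(ii) *Suppose the run does not fail. Let $2\le u\le\Lambda$, and let $\tau u$ be the total size of the blocks of size at least $u$. If $B$ lies in such a block and $G$ increases by at most $\Lambda$ over $B$, then the gap over $B$ is at most*
$$\big[\,20\Lambda\log\{16k\tau(4\tau+1)/\alpha\}\big]^{1/2}.$$

PROOF. (i) On $A$, $\widehat G$ lies on or above the chord, so $\widehat G(y)>G(y)$. Each end of the intersection is either an end of $A$ or a contact point. In both cases $G$ is there on or above the chord over $A$, and the assertion follows.

(ii) The Dvoretzky–Kiefer–Wolfowitz inequality [Massart (1990)] states that the Kolmogorov distance $\Delta$ for $b-1$ observations satisfies $P(\Delta\ge t)\le2e^{-2(b-1)t^2}$. Since $|U_i-i/b|\le\Delta$, we have
$$P(K_b\ge x)\le2e^{-x^2/(4b)}.$$
Consider a window with $w'$ spacings, block sizes $b_j$ and gap $\Gamma$, and put $a=\Gamma^2/(4w')$. For $a\ge1$ and $0<y\le1$ we have $e^{-a/y}\le ye^{-a}$. Hence, if $a\ge1$,
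$$p\le\sum_j2e^{-aw'/b_j}\le2e^{-a}.$$
In a run that does not fail, the $i$th window therefore satisfies
$$\Gamma^2\le4w'\log\{4ki(i+1)/\alpha\}.$$

Let $b$ be the size of the block containing $B$. If $b<2\Lambda$, the block itself is a window containing $B$. Otherwise $B$ lies in a window whose nominal length is in $[2\Lambda,4\Lambda)$. In either case the window has nominal length at least $u$, and $w'\le5\Lambda$. A block of size $b'$ supplies at most $4b'/u$ windows of nominal length at least $u$, and none if $b'<u$. Thus $i\le4\tau$, which completes the proof. $\square$

5.3. *Proof of Theorem* 3.2. Given any candidates, let $j$ be the least index for which the right end of $A_j$ does not exceed $z_j$. Then $A_j\subseteq[z_{j-1},z_j]$.

By symmetry it therefore suffices to treat one rise $A$, of probability $s$ and strength $r$. We shall find an event $E$, with $P(E)\ge1-\beta/(2k)$, on which every run whose interval $[z,z']$ contains $A$ fails.

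Put
$$\sigma=s/20,\qquad \nu=\nu_f(\sigma,r),\qquad \mu=\nu r^2/\sigma,\qquad L=\log\{2k/(\alpha\beta)\}.$$
Then $\mu$ and $L$ are at least $\log2$, and

$$N_f(\sigma,\rho)\le\exp(\nu\rho^2/\sigma)\qquad\text{for }\rho\ge r. \tag{5.3}$$

Every bounded interval of probability $\sigma$ has bend at most $\sigma$. Taking $\rho=s$ in (3.2) thus gives $\nu\ge(20s)^{-1}\log(20/s)$. Consequently, by taking the constant in (3.4) sufficiently large, we may assume that the three ratios

$$\frac n\nu,\qquad\frac{nr^2}{sL},\qquad\frac{ns}{L+\log(20/s)} \tag{5.4}$$

exceed any prescribed absolute constant. The same is then true of $nr$.

*Step 1: the event $E$.* For an interval $B$, let $\eta(B)$ be the supremum of $|F_n(I)-F(I)|$ over subintervals $I$ of $B$. If $F(B)\le q$, then

$$P\{\eta(B)\ge t\}\le C\exp(-cnt^2/q),\qquad0<t\le q. \tag{5.5}$$

To see this, apply Bernstein's inequality to the number of observations in $B$, and then the Dvoretzky–Kiefer–Wolfowitz inequality conditionally on that number.

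For integers $0\le i\le1/\sigma$, define the $i$th *cell* to be $\{y:i\sigma\le F(y)\le(i+2)\sigma\}$, and let $\eta_i$ be its value of $\eta$. Every interval of probability at most $\sigma$ lies in a cell.

Let $r_i$ be the infimum of the bends of bounded intervals of probability $\sigma$ in the $i$th cell. Then $r_i\le\sigma$, unless there is no such interval, in which case we put $r_i=\infty$. Cells whose indices differ by 3 or more are disjoint, so

$$\#\{i:r_i<\rho\}\le3N_f(\sigma,\rho). \tag{5.6}$$

Put $Y=\#\{i:r_i\le2\eta_i\}$. Group the cells according as $r_i<r$ or $2^jr\le r_i<2^{j+1}r$. By (5.3)–(5.6), the expected value of $Y$ is at most
$$3e^\mu+C\sum_{j\ge0}\exp\{4^j(4\nu-cn)r^2/\sigma\}\le Ce^\mu.$$

Let $E$ be the event that
$$\eta(A)\le r/8,\qquad\max_i\eta_i\le\sigma,\qquad Y\le Ce^{\mu+L}.$$
By (5.4), (5.5) and Markov's inequality, $P(E)\ge1-\beta/(2k)$ for a suitable $C$. This event does not depend on the candidates. From now on we assume that $E$ occurs, and that some run covering $A$ does not fail.

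*Step 2: the rise produces a large gap in a long block.* By (5.2), increments of $G$ and $nF$ within $A$ differ by at most $nr/4$. Hence the chord of $G$ over $A$ exceeds $G$ by at least $nr/2$ throughout the middle half of $A$. By Lemma 5.1(i), the middle half lies in a single block. The size of that block is at least $ns/2-nr/4\ge ns/4$.

Apply Lemma 5.1(ii) with $u=ns/4$ and $\Lambda=2ns$, and denote the resulting bound by $x$. We have $1\le\tau\le4/s$, $x\ge2$, and

$$(nr/2)^2\le x^2\le Cns\,(L+\log\tau). \tag{5.7}$$

The first inequality in (5.7) comes from the two parts of Lemma 5.1, applied to the intersection of $A$ with the block. By (5.4) we also have $x\le ns/120$. We shall contradict (5.7) by bounding $\tau$.

*Step 3: long blocks contain many nearly linear pieces.* Take any block of size $b\ge u$, and put $q=\lfloor b/u\rfloor$. Cut the block into $3q$ intervals, over each of which $G$ increases by $h=b/(3q)$. Then
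$$ns/12\le h\le ns/6,\qquad \varepsilon\equiv x/h\le1/10.$$
Let $l_1,\ldots,l_{3q}$ be the lengths of these intervals, and put $d_i=\log(l_{i+1}/l_i)$.

Over the union of the $i$th and $(i+1)$st intervals, $G$ exceeds its chord at the junction by $h\tanh(d_i/2)$. The gap over this pair is at most $x$, so $d_i\ge-3\varepsilon$.

Since $G$ lies below the chord of the block, the first $q$ intervals occupy at least one third of the block's length, and the last $q$ at most one third. Hence $l_{i_2}\le l_{i_1}$ for some $i_1\le q$ and $i_2>2q$.

The nonnegative numbers $d_i+3\varepsilon$, for $i_1\le i<i_2$, therefore have average at most $3\varepsilon$. At least half of them satisfy $|d_i|\le3\varepsilon$. Keeping only even or only odd $i$, we obtain at least $q/4$ nonoverlapping pairs with this property.

For such a pair the junction lies in the middle third of its length, and there $G$ exceeds the chord by at most $3x/2$. The least concave majorant over the pair exceeds the chord by at most $5x/2$ at the junction. By concavity it does so by at most $15x/2$ everywhere. Thus $G$ is within $8x$ of its chord over the pair.

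Summing over blocks, and using $q\ge b/(2u)$, we obtain at least $\tau/8$ nonoverlapping pairs of this kind.

*Step 4: bounding $\tau$.* Each pair contains at least $ns/6-2>3n\sigma$ observations, whereas on $E$ no cell contains more than $3n\sigma$. Each pair therefore contains an interval $B$ of probability $\sigma$. Over $B$, $G$ is within $16x$ of its chord. If $B$ lies in the $i$th cell, then by (5.2),
$$nr_i\le n\kappa(B)\le17x+n\eta_i.$$
So either $r_i\le34x/n$ or $r_i\le2\eta_i$. A cell contains at most two of the intervals $B$. With $\rho=r+35x/n$, it follows from (5.6) that
$$\tau/16\le3N_f(\sigma,\rho)+Y.$$

By (5.7) and (5.4),
$$\nu\rho^2/\sigma\le2\mu+C(\nu/n)(L+\log\tau)\le2\mu+\tfrac12(L+\log\tau).$$
Now (5.3) gives $\tau\le Ce^{2\mu+L}\tau^{1/2}$, whence $\log\tau\le C(\mu+L)$. Substituting into (5.7),
$$n^2r^2\le Cns(\mu+L)\le C(n\nu r^2+nsL).$$
This is impossible when the first two ratios in (5.4) are sufficiently large. The theorem is proved.

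5.4. *Proof of Theorem* 3.3. Here constants may depend on $k$ and on $\Delta=1-\alpha-\beta$, and in part (ii) on $\alpha$ and $\beta$. The existence of the competing test implies the following: the $\chi^2$ divergence of any mixture of $n$-fold products of ripples, from the $n$-fold product of any member of $\mathcal F_k$, is at least $4\Delta^2$.

Given a bounded interval $J$ of probability $5s$, and $r\le\rho\le s/8$, define $f_{J,\rho}$ as follows. Outside $J$ it equals $f_0$. On the ten equal subintervals of $J$ it equals the average of $f_0$ over $J$, multiplied by $1\pm8\rho/s$, with signs
$$-,+,\ +,-,\ -,+,\ +,-,\ -,+.$$
Each consecutive pair of subintervals, grouped as shown, has probability $s$ and is a rise or a fall of strength $\rho$. Thus $f_{J,\rho}$ is an $(s,r)$-ripple.

There is an interval on which $f_0$ is positive and monotone, and varies by a factor of at most $1+1/160$. For small $s$ we may take $J$ inside it. Replacing $f_0$ on $J$ by its average gives a member of $\mathcal F_k$, from which $f_{J,r}$ has $\chi^2$ divergence $320r^2/s$. Hence $(1+320r^2/s)^n\ge1+4\Delta^2$, and so

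$$n\ge c\,s/r^2. \tag{5.8}$$

Next fix $\rho\in[r,s/8]$, put $N=N_{f_0}(20s,\rho)$, and take $N$ intervals as in the definition of that quantity. The density $f_0$ is monotone on all but at most $2k-1$ of them.

On such an interval $A$, the difference $F_0-\ell_A$ is convex or concave, vanishes at the ends, and is bounded by $\rho$. On the middle third of $A$, measured by length, $f_0$ therefore differs from its average over $A$ by a relative amount of at most $3\rho/(20s)$. That third contains an interval $J$ of probability $5s$, and
$$\int(f_{J,\rho}-f_0)^2/f_0\le C\rho^2/s.$$

The perturbations $f_{J,\rho}-f_0$ have nonoverlapping supports and integrate to zero. Under $f_0$, the product of the likelihood ratios of two different ones therefore has mean 1. Applying the first paragraph to their uniform mixture gives, for $N\ge2k$,
$$4\Delta^2\le(N-2k+1)^{-1}\exp(Cn\rho^2/s).$$
Use this when $N$ exceeds a suitable constant, and (5.8) otherwise. We obtain

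$$n\ge c\,(s/\rho^2)\log\{2+N_{f_0}(20s,\rho)\},\qquad r\le\rho\le s/8. \tag{5.9}$$

The interval used to derive (5.8) shows that $N_{f_0}(20s,s/8)\ge s^{-1/2}$ for small $s$. Since always $N_{f_0}\le1/(20s)$, the right side of (5.9) for $\rho>s/8$ is at most a constant multiple of its value at $\rho=s/8$. This proves (i).

For (ii), let $f$ be a $(400s,r)$-ripple of $f_0$, located on an interval $J$. If $s$ is small, $J$ has smaller probability than each member of the chain in (3.5), so it overlaps $t\le2$ of them, and these are consecutive. Remove those members. In their place insert $t+2$ consecutive pieces of the ripple, starting with a rise or a fall as the alternation requires. The result is a chain of length $2k$ for $f$.

For the new members, note that $N_f(20s,\rho)\le N_{f_0}(20s,\rho)+102$, and so $\nu_f(20s,r)\le C\nu_{f_0}(20s,r)$. By (i) and (3.3), their terms in (3.4) are at most $Cn$. By (3.3), the terms for the old members are bounded independently of $s$, while $n\ge c/s$ by (5.8). Theorem 3.2 now gives (ii).

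5.5. *Proof of Theorem* 3.4. Put $\delta=n^{-1}\log\{2kn/(\alpha\beta)\}$. Apply Bernstein's inequality to the intervals whose ends are quantiles of orders $i/n$. With probability at least $1-\beta$, every interval $I$ then satisfies
$$|F_n(I)-F(I)|\le C[\{\delta F(I)\}^{1/2}+\delta].$$
Assume that this holds, and that for some candidates no run fails. We shall show that $\mathcal H^2(f,\mathcal F_k)\le Cm\delta\log n$, which suffices.

Consider an interval $[z,z']=[z_{j-1},z_j]$ with $j$ even; odd $j$ is treated by reflection. Apply Lemma 5.1 with $u=2$ and $\Lambda=nF_n(A)+2$, noting that blocks of size 1 have no gap. For every bounded interval $A\subseteq[z,z']$ we obtain

$$\max_A\,(\ell_A-F)\le C[\{\delta F(A)\}^{1/2}+\delta]. \tag{5.10}$$

On $[z,z']$, let $\widehat F$ be the least concave majorant of $F$, and let $g$ be its derivative. Then $g$ is nonincreasing and has the same integral there as $f$. Combining the $2k$ pieces gives a density $g\in\mathcal F_k$.

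Outside the set $\{\widehat F>F\}$ we have $g=f$ almost everywhere. On each component $J$ of that set, $g$ is a positive constant and $F$ lies below its chord. We claim that for every interval $I\subseteq J$,

$$\big|F(I)-g|I|\big|\le C\{(\delta g|I|)^{1/2}+\delta\}. \tag{5.11}$$

For the upper bound we may assume $F(I)\ge\delta$. Extend $I_0=I$ to the left to give intervals $I_1,I_2,\ldots$, doubling the probability at each step, and stopping when the left end of $J$ is reached. Put $a_i=F(I_i)/|I_i|$. The last of these averages is at most $g$.

Applying (5.10) to $I_{i+1}$, at the left end of $I_i$, gives
$$1-a_{i+1}/a_i\le C\{\delta/F(I_i)\}^{1/2}.$$
These bounds decrease geometrically, so $g/a_0\ge1-C\{\delta/F(I)\}^{1/2}$. This gives the upper bound in (5.11). In particular $F(I)\le2g|I|+C\delta$ for every $I\subseteq J$.

For the lower bound, extend $I$ to the right instead, doubling the length until the right end of $J$ is reached. The last average is now at least $g$. By (5.10) and the upper bound just proved,
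$$(a_{i+1}-a_i)|I_i|\le C\{(\delta g|I_i|)^{1/2}+\delta\}.$$
Dividing by $|I_i|$ and summing completes the proof of (5.11).

Cut the line at the candidates and at the turning points of $f$. This gives at most $2(m+k)$ pieces. On a piece where $F$ is convex, $\widehat F-F$ is concave, so the piece meets at most one component $J$. A piece where $F$ is concave cannot contain a component, so it meets at most two. Hence $f=g$ almost everywhere outside at most $8m$ intervals $B$, on each of which $f$ is monotone, $g$ is constant and (5.11) holds.

For $0<t\le1$, the subsets of $B$ on which $f>(1+t)g$ and $f<(1-t)g$ are intervals. By (5.11), each has $g$-measure at most $C\delta/t^2$. Also by (5.11), the integral of $f-g$ over $B\cap\{f>2g\}$ is at most $C\delta$.

Finally, $(f^{1/2}-g^{1/2})^2$ is at most both $|f-g|$ and $(f-g)^2/g$. Therefore
$$\int_B(f^{1/2}-g^{1/2})^2\le C\delta+\int_0^12t\min(1,C\delta/t^2)\,dt\le C\delta\log n.$$
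Summing over $B$ proves the theorem.

5.6. *Proof of Corollary* 4.1. Let $s$ be of exact order $h$. Consider an interval of probability $s$ within the support of $f_0$, whose image under $F_0$ is at distance $d\ge s$ from $Z$.

As a function of $u=F_0(x)$, $\log f_0$ has derivative $f_0'/f_0^2$. On our interval this has constant sign and modulus at least $c_0d^{\theta-1}$. The two halves of the interval, each of probability $s/2$, therefore have lengths in ratio at least $\exp(c_0d^{\theta-1}s/2)$. So the bend is at least
$$\tfrac12s\tanh(c_0d^{\theta-1}s/4)\ge c\,s^2d^{\theta-1}.$$

Among nonoverlapping intervals of probability $s$, only a bounded number can come within distance $s$ of $Z$ in this sense, leave the support, or overlap the perturbation. Hence
$$N_{f_n}(s,\rho)\le C\{1+(\rho/h^{\theta+1})^{1/(\theta-1)}\},$$
where the constants do not depend on $n$ or $\rho$. For $r\ge ch^{\theta+1}$ this gives $\nu_{f_n}(s,r)\le Ch^{-(2\theta+1)}$. The remaining members of the chain contribute bounded terms to (3.4), by (3.3). Thus (3.4) holds for each fixed $\beta$ and all sufficiently large $n$, which proves the corollary.
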